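# A stratified homotopy hypothesis for algebraic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stratified homotopy hypothesis asserts that exit paths embed stratified spaces, taken up to stratified homotopy, fully faithfully into layered $(\infty,1)$-categories. We prove an algebraic version in which no homotopy relation is imposed. Let $k$ be a finitely generated field of characteristic zero. Every quasi-projective $k$-variety $Y$ has arbitrarily fine finite Whitney stratifications with the following property. For every seminormal stratified variety $X$, the morphisms $X\to Y$ that are dominant on strata correspond bijectively to the isomorphism classes of dominant functors between the étale fundamental categories over the Galois group of $k$. Every morphism into $Y$ is dominant on strata for suitable such stratifications. This is a Hom-form of Grothendieck's anabelian conjecture for arbitrary quasi-projective targets, using a single finite stratification in place of the whole étale topos.

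## 1 Introduction

Stratifications were developed by Whitney, Thom and Mather to make singular varieties accessible to topology [Whi65, Mat70]. Following MacPherson, one replaces the fundamental groupoid of a stratified space by a category of exit paths. The stratified homotopy hypothesis of Ayala, Francis and Rozenblyum [AFR19] predicts that this construction is fully faithful once maps are taken up to stratified homotopy. For topological stratified spaces, this has been established in work of Douteau, Haine and Waas [Hai18, DW21, Waa24b]. The resulting homotopy theory is that of *layered* $\infty$-categories, in which all endomorphisms are invertible. Combinatorial models for it are constructed in [Waa24a].

Layered $\infty$-categories were introduced by Barwick, Glasman and Haine [BGH18], who used them to study schemes. A stratified variety $(X,P)$ over a field $k$ has an étale fundamental category $\Pi(X,P)$. This is a profinite layered category over the absolute Galois group $G_k$. One may therefore ask whether the hypothesis holds for the varieties themselves, with algebraic maps in place of homotopy classes:

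> Once a variety is stratified finely enough, algebraic maps into it are the same thing as functors into its fundamental category.

Two extreme cases go back to Grothendieck's letter to Faltings [Gro83], and concern finitely generated fields of characteristic zero.

The first uses *all stratifications at once*, that is, the whole étale topos. Voevodsky [Voe90] showed that morphisms out of normal varieties can be recovered from it. This was translated into the language of Galois categories in [BGH18], and extended to seminormal schemes and further base fields in [CHW24, CS24]. The input here is very large. It includes the Zariski space of the target and the absolute Galois groups of all its residue fields.

The second uses *a single stratum*, that is, the fundamental group. Mochizuki [Moc99] treated dominant maps to hyperbolic curves. Iterated fibrations of such curves were studied by Hoshi [Hos14], Schmidt and Stix [SS16] and Carlson [Car26]. In particular, every point of a smooth variety has a basis of anabelian neighbourhoods [SS16, Cor. 1.7]. Here the input is small, but only very special varieties are covered.

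The goal of this paper is to combine the generality of the first case with the finiteness of the second. Our main results (Theorems 3.1.2 and 3.2.3) are as follows. Let $k$ be finitely generated over $\mathbb Q$. Every quasi-projective $k$-variety $Y$ has arbitrarily fine finite Whitney stratifications $Q$, which we call *anabelian*, such that for every seminormal stratified $k$-variety $(X,P)$ the map
$$
\left\{\begin{array}{c}k\text{-morphisms }X\to Y\text{ that map each}\\ \text{stratum dominantly to a stratum}\end{array}\right\}
\longrightarrow
\left\{\begin{array}{c}\text{dominant functors over }G_k\\ \Pi(X,P)\to\Pi(Y,Q)\end{array}\right\}\Big/\cong
$$
is a bijection. A functor is *dominant* if, on each stratum, it is open on fundamental groups and non-zero in top cohomological degree (Definition 2.2.1). The target may be singular, reducible or proper, and it may be simply connected. One stratification of $Y$ serves for all sources. Moreover, every morphism into $Y$ occurs on the left for a suitable choice of $P$ and $Q$ (Proposition 3.1.3).

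In more detail, Section 2 deals with one stratum at a time. In Section 2.1 we construct the strata as finite covers of towers of punctured lines. This is a form of Artin's good neighbourhoods [SGA4, XI], and the projections involved are those used by Nori [Nor02]. In Section 2.2 we show that dominant homomorphisms into their fundamental groups are geometric. We do so by applying Mochizuki's theorem over the function fields of the tower. That method is Hoshi's, and this subsection should be read as a variant of [Hos14, SS16, Car26]. Section 2.3 contains the main new ingredient: the Galois action along an arc singles out its limit in the normalized universal cover, however singular the boundary is (Proposition 2.3.4).

In Section 3 we pass from one stratum to many. We construct anabelian stratifications in Section 3.1 and prove the main theorem in Section 3.2. The morphisms found on the individual strata are glued by Kummer theory, whose use for recovering functions goes back to [Voe90]. Proposition 2.3.4 then shows that the glued morphism induces the given functor on all exit paths. Finally, in Section 3.3 we deduce the full faithfulness statement and discuss the hypotheses.

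### 1.1 Language and notation

**Notation 1.1.1.** We fix a field $k$, finitely generated over $\mathbb Q$, an algebraic closure $\bar k\subset\mathbb C$, and a prime $\ell$.

- A *variety* is a reduced separated $k$-scheme of finite type. It is *seminormal* if every finite bijective morphism to it from a variety, with trivial residue field extensions, is an isomorphism (see [Stacks, Tag 0EUK]). Normal varieties are seminormal.
- A *stratification* $P$ of a variety $X$ is a finite partition into connected smooth locally closed subvarieties, such that the relations $T\le S$ for $T\cap\overline S\neq\emptyset$ generate a partial order.
- $\mathbf{Cons}(X,P)$ is the category of étale sheaves of finite sets that are locally constant on every stratum. For the one-element stratification of a connected smooth variety $S$ we write $\mathbf{Loc}(S)$. We identify subterminal sheaves with open subsets.
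- A *$k$-functor* between such categories is a functor preserving finite limits and finite colimits, together with an isomorphism making it compatible with pullback from $\mathbf{Loc}(\operatorname{Spec}k)$. Isomorphisms of $k$-functors must respect this datum.
- We write $\pi_1(S)$ for the étale fundamental group and $\Delta_S$ for the kernel of $\pi_1(S)\to G_k$. Isomorphism classes of $k$-functors $\mathbf{Loc}(V)\to\mathbf{Loc}(S)$ are described by continuous homomorphisms $\pi_1(S)\to\pi_1(V)$ over $G_k$, up to conjugation by $\Delta_V$.

**Remark 1.1.2.** The objects of $\Pi(X,P)$ are the geometric points of $X$, and its morphisms are the natural transformations between the stalk functors on $\mathbf{Cons}(X,P)$. By exodromy [BGH18], continuous functors $\Pi(X,P)\to\Pi(Y,Q)$ over $G_k$ are the same as $k$-functors $\mathbf{Cons}(Y,Q)\to\mathbf{Cons}(X,P)$. We state and prove everything in the latter language, so this translation is not used below.

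**Notation 1.1.3.** A *trait* in $X$ is a $k$-morphism $\gamma\colon\operatorname{Spec}\kappa[[t]]\to X$, where $\kappa\subset\bar k$ is finite over $k$. We write $K=\kappa((t))$, fix an algebraic closure $\bar K\supset\bar k$, and put $D=\operatorname{Gal}(\bar K/K)$. If $\gamma$ has special point $x$ and generic point $\eta$, then every étale sheaf $F$ has a $D$-equivariant cospecialization map
$$\tau_\gamma\colon F_{\bar x}\to F_{\bar\eta}.$$
Traits play the role of exit paths. Any closed point in the closure of a locally closed subvariety $W$ is the special point of a trait with generic point in $W$.

We will repeatedly use that $\bigcap_m (L^\times)^m=1$ for every field $L$ that is finitely generated over $\mathbb Q$.

## 2 Anabelian geometry over a single stratum

### 2.1 Towers of punctured lines

**Definition 2.1.1.** An open subset $U\subset\mathbb A^m$ is a *tower* if $U=\{F_1\cdots F_m\ne0\}$, for polynomials $F_j\in k[z_1,\dots,z_j]$ such that:

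1. $F_j$ is monic in $z_j$ of degree $d_j\geq 1$, and $d_j\ge2$ for $j\ge2$;
2. the discriminant of $F_j$ with respect to $z_j$ vanishes nowhere on $U_{j-1}:=\{F_1\cdots F_{j-1}\neq0\}\subset\mathbb A^{j-1}$.

An open subset $U\subset\mathbb P^n$ is a *projective tower* if, in suitable coordinates $x_0,\dots,x_n$, its cone $\widehat U\subset\mathbb A^{n+1}$ is a tower defined by homogeneous polynomials $F_0,\dots,F_n$, with $F_0=x_0$ and with $x_j$ dividing $F_j$.

For a projective tower, every coordinate $x_i$ is a unit on $\widehat U$ and so induces an isomorphism $\widehat U\cong U\times\mathbb G_m$. In the chart $x_0=1$, the set $U$ is a tower in $\mathbb A^n$ with all $d_j\ge 2$. The algebra $\mathcal O(U)$ is generated by units.

**Lemma 2.1.2.** *Let $Z$ be an irreducible projective variety of dimension $n$ and let $W\subset Z$ be a dense open subset. There are a finite surjection $f\colon Z\to\mathbb P^n$ and a projective tower $U$ such that $V=f^{-1}(U)$ lies in $W$ and is étale over $U$.*

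We call a subset of the form $V=f^{-1}(U)$, étale over a projective tower $U$, a *standard open subset* of $Z$.

*Proof.* Choose $f$ by Noether normalization. There is a non-zero form $G$ vanishing on $f(Z\setminus W)$ and on the image of the locus where $f$ is not étale. It suffices to find a projective tower in $\{G\ne0\}$, which we do by induction on $n$. The case $n=0$ is trivial.

For $n\geq1$, choose coordinates with $G(0,\dots,0,1)\ne0$. Let $F_n$ be the product of the distinct irreducible factors of $G\,x_n(x_n-x_0)$, scaled to be monic in $x_n$. Its discriminant is a non-zero form in $x_0,\dots,x_{n-1}$. Apply the inductive hypothesis to this form. The resulting change of the first $n$ coordinates does not affect the required properties of $F_n$. ∎

**Recollection 2.1.3.** Let $U$ be a tower and let $C$ be a geometric fibre of $U_j\to U_{j-1}$. Then $C$ is an affine line with $d_j$ punctures, and its fundamental group $\Delta_C$ is free profinite of rank $d_j$. The sequence
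$$1\to\Delta_C\to\pi_1(U_j)\to\pi_1(U_{j-1})\to1$$
is exact. Towers and their finite étale covers are étale $K(\pi,1)$-spaces (see [SS16, §2]).

We also need two facts from group theory.

1. A topologically finitely generated closed normal subgroup of a free profinite group of finite rank at least $2$ is trivial or open [RZ10, §8.6].
2. Profinite completion preserves short exact sequences whose kernel is free of finite rank at least $2$, since the completed kernel is centre-free [And74].

### 2.2 Dominant homomorphisms

In this subsection, $V=f^{-1}(U)$ is a standard open subset of dimension $n$, and $S$ is any connected smooth variety. Cohomology with coefficients in $\mathbb Z_\ell(n)$ means the inverse limit of cohomology with finite coefficients.

**Definition 2.2.1.** A $k$-functor $\mathbf{Loc}(V)\to\mathbf{Loc}(S)$, given by $\theta\colon\pi_1(S)\to\pi_1(V)$, is *dominant* if $\theta$ has open image and the image of
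$$H^n(\pi_1(V),\mathbb Z_\ell(n))\xrightarrow{\ \theta^*\ }H^n(\pi_1(S),\mathbb Z_\ell(n))\longrightarrow H^n(S_{\bar k},\mathbb Z_\ell(n))$$
contains a non-torsion class.

**Recollection 2.2.2** (Mochizuki [Moc99, Thm. A], in its profinite form). Let $F$ be finitely generated over $\mathbb Q$. Let $W$ be a smooth geometrically connected $F$-variety and let $C$ be a hyperbolic curve over $F$. Every open homomorphism $\pi_1(W)\to\pi_1(C)$ over $G_F$ is induced, up to conjugation by $\Delta_C$, by a dominant $F$-morphism $W\to C$.

**Lemma 2.2.3.** *Let $\alpha\in H^n(S_{\bar k},\mathbb Z_\ell(n))$ be $G_k$-invariant and non-torsion. For large $m$, the reduction of $\alpha$ modulo $\ell^m$ is non-zero at every generic point of $S_{\bar k}$.*

*Proof.* The generic points are conjugate, so it suffices to find one. Choose a smooth compactification of $S_{\bar k}$ with simple normal crossings boundary. Let $B^{(q)}$ be the disjoint union of the $q$-fold intersections of boundary components. There is a Leray spectral sequence
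$$E_2^{p,q}=H^p(B^{(q)},\mathbb Q_\ell(n-q))\Longrightarrow H^{p+q}(S_{\bar k},\mathbb Q_\ell(n)),$$
equivariant for an open subgroup of $G_k$. By [Del74], $E_2^{p,n-p}$ is pure of weight $-p$. For $p>0$, its subquotients therefore have no non-zero invariants. It follows that $\alpha$ has non-zero image in $E_2^{0,n}$, on some component of $B^{(n)}$.

Let $R$ be the strict local ring of the compactification at the generic point of this component. Denote its residue field by $\Omega$, and let $t_1,\dots,t_n$ be local equations of the boundary. For large $m$, the class $\alpha$ is non-zero in
$$H^n(R[1/t_1\cdots t_n],\mu_{\ell^m}^{\otimes n})=\mathbb Z/\ell^m.$$
This group maps isomorphically to the cohomology of the field $\Omega((t_1))\cdots((t_n))$. That field contains the function field of a component of $S_{\bar k}$, which proves the claim. ∎

**Proposition 2.2.4.** *A $k$-functor $\mathbf{Loc}(V)\to\mathbf{Loc}(S)$ is dominant if and only if it is isomorphic to $\varphi^*$ for a dominant $k$-morphism $\varphi\colon S\to V$.*

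*Proof.* A dominant morphism $\varphi$ is open on fundamental groups. Let $v_i$ be the pullback to $S$ of the unit $x_i/x_0$ on $U$. The $v_i$ are algebraically independent, so $d\log v_1\wedge\dots\wedge d\log v_n\neq0$. A non-zero logarithmic form has non-zero cohomology class [Del71, 3.2.13–14]. By the comparison theorem, the cup product of the Kummer classes of the $x_i/x_0$ has non-torsion image in $H^n(S_{\bar k},\mathbb Z_\ell(n))$. Hence $\varphi^*$ is dominant.

Conversely, let $\theta$ be dominant, and write $L=k(S)$. We regard $\pi_1(V)$ as an open subgroup of $\pi_1(U)$, and $U$ as a tower $U_n\to\dots\to U_0=\operatorname{Spec}k$ with hyperbolic fibres. Let $\theta_j\colon\pi_1(S)\to\pi_1(U_j)$ be the induced open homomorphisms. We prove the following by induction on $j$.

*Claim.* There is a $k$-embedding $k(U_j)\hookrightarrow L$ that induces the composite of $G_L\to\pi_1(S)$ and $\theta_j$, up to conjugation by $\Delta_{U_j}$.

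This is clear for $j=0$. Assume it for some $j<n$. After conjugating $\theta$ and the subgroup $\pi_1(V)$, we may assume that the two homomorphisms are equal. Put $F=k(U_j)$, and let $F'$ be its algebraic closure in $L$. Choose a dense open subset of $S$ on which the rational map to $U_j$ is defined, and let $W$ be its generic fibre. Then $W$ is smooth and geometrically connected over $F'$, and the maps $G_L\to\pi_1(W)\to\pi_1(S)$ are surjective.

Let $C/F$ be the generic fibre of $U_{j+1}\to U_j$. By Recollection 2.1.3,
$$\pi_1(C)=G_F\times_{\pi_1(U_j)}\pi_1(U_{j+1}).$$
Thus $\theta_{j+1}$ induces a homomorphism $\theta'\colon\pi_1(W)\to\pi_1(C_{F'})$ over $G_{F'}$. Let $\Delta_W$ be the kernel of $\pi_1(W)\to G_{F'}$. The group $\theta'(\Delta_W)\subset\Delta_C$ is topologically finitely generated. It is normal in the image of $\theta_{j+1}$, and hence in an open subgroup of $\Delta_C$. So it is trivial or open in $\Delta_C$.

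Suppose that it is trivial. Then $G_L\to\pi_1(U_{j+1})$ factors through $G_{F'}$. Consequently, $G_{L\bar k}\to\Delta_V$ factors through the group
$$H=G_{F'\bar k}\times_{\pi_1(U_{j+1})}\Delta_V.$$
The field $F'\bar k$ has transcendence degree $j$ over $\bar k$, so $G_{F'\bar k}$ has cohomological dimension at most $j$. The kernel of $H\to G_{F'\bar k}$ is a closed subgroup of an iterated extension of $n-j-1$ free profinite groups. Hence $H$ has cohomological dimension at most $n-1$. Every class in $H^n(\pi_1(V),\mu_{\ell^m}^{\otimes n})$ therefore vanishes at a generic point of $S_{\bar k}$. As classes coming from $S$ are $G_k$-invariant, this contradicts Lemma 2.2.3 and the dominance of $\theta$.

It follows that $\theta'$ is open. By Recollection 2.2.2, it is induced by a dominant morphism $W\to C_{F'}$. This proves the claim for $j+1$.

For $j=n$ we obtain an embedding $k(U)\hookrightarrow L$. If $u$ is a unit on $U$, the Kummer classes of its image in $L^\times$ come from $\pi_1(S)$. Its order along every prime divisor of $S$ is then divisible by all integers, so it is a unit on $S$. Since $\mathcal O(U)$ is generated by units, we obtain a dominant morphism $g\colon S\to U$. It induces $\theta_n$, because $G_L\to\pi_1(S)$ is surjective. Finally, $\theta_n$ takes values in $\pi_1(V)$. By covering theory, $g$ lifts to a morphism $\varphi\colon S\to V$ inducing $\theta$. ∎

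### 2.3 Local groups and the uniqueness of limits

We now turn to the way in which a tower is attached to its boundary. As in topology (compare [Jan20]), this is governed by the fundamental groups of small punctured neighbourhoods.

**Construction 2.3.1.** Let $U\subset M$ be a tower in $M=\mathbb A^m$ or a projective tower in $M=\mathbb P^n$. Let $\widetilde U\to U_{\bar k}$ be the universal pro-finite-étale cover, and let $\widetilde M$ be the normalization of $M$ in $\widetilde U$. The group $\pi_1(U)$ acts on $\widetilde M$. Its subgroup $\Delta_U$ acts transitively on the points over any closed point of $M_{\bar k}$. We write $\Lambda_{\tilde y}\subset\Delta_U$ for the stabilizer of a closed point $\tilde y$.

Now let $M=\mathbb A^m$ with $m\geq1$. Put $M'=\mathbb A^{m-1}$ and $U'=U_{m-1}$, and let $\Delta_C$ be the kernel of $\Delta_U\to\Delta_{U'}$. The polynomial $F_m$ splits into linear factors $z_m-r$ over $\mathcal O(\widetilde M')$. Call a root $r$ *distant from* $\tilde y$ if $z_m-r$ does not vanish at $\tilde y$. Let $N_{\tilde y}$ be the closed subgroup generated by the inertia groups of the prime divisors of $\widetilde M$ lying over $\{z_m=r\}$, for all distant roots $r$. This is a normal subgroup of $\Delta_C$. By construction,
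$$gN_{\tilde y}g^{-1}=N_{g\tilde y}\qquad\text{for all }g\in\pi_1(U).$$

**Lemma 2.3.2.** *Let $\tilde y'$ be the image of $\tilde y$ in $\widetilde M'$. Then $\Lambda_{\tilde y}\to\Lambda_{\tilde y'}$ is surjective, and*
$$\Delta_C=N_{\tilde y}\rtimes(\Lambda_{\tilde y}\cap\Delta_C).$$

*Proof.* The statement is geometric, so we may work with complex points. Let $y=(y_1,\dots,y_m)$ be the image of $\tilde y$. Call a polydisc $W=W_1\times\dots\times W_m$ centred at $y$ *adapted* if, for every $j$:

- $F_j(y_1,\dots,y_{j-1},-)$ has no zero in $\overline W_j\setminus\{y_j\}$;
- $F_j(w,-)$ has no zero on $\partial W_j$, for all $w\in W_1\times\dots\times W_{j-1}$.

Choosing the radii in descending order of $j$ shows that adapted polydiscs form a neighbourhood basis of $y$. Write $W=W'\times W_m$ and $B=W'\cap U'$. Over the connected manifold $B$, the roots of $F_m$ are distinct and never cross $\partial W_m$. Thus we have inclusions of fibre bundles over $B$,
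$$W\cap U\ \subset\ U_B\ \subset\ U_B^+.$$
Here $U_B$ is the preimage of $B$ in $U$, and $U_B^+$ is obtained from it by filling in the roots outside $W_m$. The composite inclusion is a homotopy equivalence on fibres, and hence a homotopy equivalence.

The number of roots in $W_m$ is the multiplicity of $y_m$ as a root of $F_m(y_1,\dots,y_{m-1},-)$. By induction on $m$, shrinking an adapted polydisc therefore does not change the homotopy type of $W\cap U$. Normal complex spaces are locally irreducible. So, for any finite étale cover of $U$, the points of the normalization over $y$ correspond to the components of the preimage of $W\cap U$. It follows that the closure of the image of $\pi_1(W\cap U)$ in $\Delta_U$ is the stabilizer of a point over $y$. All such points are conjugate, so we may assume that it is $\tilde y$. The bundle $W\cap U\to B$ has connected fibres, which proves the first assertion.

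The inclusions above exhibit $\pi_1(W\cap U)$ as a retract of $\pi_1(U_B)$. The kernel $N_0$ of the retraction is normally generated by the meridians of the distant roots. It lies in the fundamental group of the fibre, and its closure in $\Delta_C$ is $N_{\tilde y}$. Passing to profinite completions gives
$$\widehat\pi_1(U_B)=\overline{N_0}\rtimes\widehat\pi_1(W\cap U).\tag{1}$$

We show by induction on $m$ that $\widehat\pi_1(U_B)\to\Delta_U$, and hence $\widehat\pi_1(W\cap U)\to\Delta_U$, is injective. For $m=1$ we have $U_B=U$. For $m\geq2$, the fibre has free fundamental group of rank at least $2$. By Recollection 2.1.3, the two groups are then extensions of $\widehat\pi_1(B)$ and of $\Delta_{U'}$ by the same group $\Delta_C$. The map $\widehat\pi_1(B)\to\Delta_{U'}$ is injective by the inductive hypothesis, and injectivity follows.

Thus (1) is a decomposition $N_{\tilde y}\rtimes\Lambda_{\tilde y}$ of a subgroup of $\Delta_U$ containing $\Delta_C$. Intersecting with $\Delta_C$ gives the second assertion. ∎

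The next lemma is the analogue over $K=\kappa((t))$ of a standard fact about centralizers of Galois sections (compare [Sti13]).

**Lemma 2.3.3.** *Let $C$ be a smooth affine geometrically connected curve over $K$ with a rational point, and let $D$ act on $\Delta_C$ through this point. Then $\Delta_C^D=1$.*

*Proof.* First, a semi-abelian variety over $K$ has only finitely many rational torsion points. For tori, this holds because finite extensions of $K$ contain only finitely many roots of unity. For an abelian variety, the torsion injects into the $\kappa$-points of the special fibre of the Néron model, since $\kappa$ has characteristic zero. A commutative algebraic group over $\kappa$ has finitely many rational torsion points, by Chevalley's structure theorem and the Mordell–Weil–Néron theorem.

Now let $1\neq\delta\in\Delta_C^D$. Choose a characteristic open subgroup not containing $\delta$, and let $A$ be the subgroup generated by it and $\delta$. Then $A$ is stable under $D$, and $\delta$ has a non-zero invariant image in $A^{\mathrm{ab}}$. The group $A\rtimes D$ defines a geometrically connected cover of $C$, and $A^{\mathrm{ab}}$ is the full Tate module of its generalized Jacobian. By the first paragraph, this Tate module has no non-zero invariants, a contradiction. ∎

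**Proposition 2.3.4.** *Let $U\subset M$ be a tower or a projective tower. Let $\gamma$ be a trait in $M$ with special point $y$ and generic point $\eta\in U$. Choose a lift $\tilde\eta\in\widetilde U(\bar K)$ of $\bar\eta$, and let $s\colon D\to\pi_1(U)$ be the associated homomorphism. Then $s(D)$ fixes exactly one point of $\widetilde M$ over $\bar y\in M_{\bar k}$.*

*Proof.* Since $\widetilde M\to M$ is integral, $\tilde\eta$ extends over the valuation ring of $\bar K$. Its special point $\tilde y$ is fixed by $s(D)$. It remains to prove uniqueness.

Let $M=\mathbb A^m$. We argue by induction on $m$, the case $m=0$ being trivial. Suppose that $\delta\tilde y$ is fixed, with $\delta\in\Delta_U$. We are free to multiply $\delta$ on the right by elements of $\Lambda_{\tilde y}$. By the inductive hypothesis, the image of $\delta$ in $\Delta_{U'}$ fixes $\tilde y'$. By the first part of Lemma 2.3.2, we may assume $\delta\in\Delta_C$. By the second part, we may even assume $\delta\in N_{\tilde y}$.

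For $d\in D$, consider
$$c(d)=\delta^{-1}\,s(d)\,\delta\,s(d)^{-1}.$$
This element fixes $\tilde y$, because $s(d)$ fixes both $\tilde y$ and $\delta\tilde y$. It also lies in $N_{\tilde y}$, because $s(d)$ normalizes that group. Hence $c(d)\in N_{\tilde y}\cap\Lambda_{\tilde y}=1$, so $\delta$ commutes with $s(D)$.

Take for $C$ the fibre of $U\to U'$ through $\eta$. It is a curve over $K$ with rational point $\eta$, and the resulting action of $D$ on $\Delta_C$ is conjugation by $s$. Lemma 2.3.3 gives $\delta=1$.

Now let $M=\mathbb P^n$. Choose $i$ with $x_i(y)\ne0$, and let $A\subset\mathbb P^n$ be the corresponding affine chart. We identify $\{x_i\ne0\}\subset\mathbb A^{n+1}$ with $A\times\mathbb G_m$, and $\widehat U$ with $U\times\mathbb G_m$. Over this open set, the normalized universal cover of $\widehat U$ is $\widetilde A\times_{\bar k}\widetilde{\mathbb G}_m$. Consider the trait $(\gamma,1)$, with a lift $(\tilde\eta,\tilde1)$. Any fixed point $\tilde y_1$ over $\bar y$ gives a fixed point $(\tilde y_1,\tilde1)$ over $(\bar y,1)$. Uniqueness thus follows from the affine case, applied to $\widehat U$. ∎

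## 3 Anabelian geometry over varying strata

### 3.1 Anabelian stratifications

**Definition 3.1.1.** Let $Y\subset\mathbb P^N$ be a quasi-projective variety. A stratification $Q$ of $Y$ is *anabelian* if it satisfies the following conditions.

- **(A1)** The closure of each stratum is a union of strata, and the induced partition of $Y(\mathbb C)$ satisfies Whitney's conditions.
- **(A2)** Each stratum is a standard open subset of its closure in $\mathbb P^N$.
- **(A3)** $Y$ is covered by affine open subsets $Y_\alpha$ that are unions of strata. Each $\mathcal O(Y_\alpha)$ has a finite set of generators $g$ such that the zero sets of $g$ and of $g-1$ are unions of strata.

**Theorem 3.1.2.** *Every finite partition of a quasi-projective variety $Y$ into locally closed subsets is refined by an anabelian stratification.*

*Proof.* Choose a finite affine cover and generators of the coordinate rings. Refine the partition so that the $Y_\alpha$, and the zero sets of all $g$ and $g-1$, are unions of pieces. Every further refinement then satisfies (A3).

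We construct the strata by descending induction on their dimension. Suppose that $Y_d\subset Y$ is closed of dimension at most $d$, and that its complement has been stratified. In each $d$-dimensional irreducible component of $Y_d$, choose a smooth dense open subset $W$ such that:

- $W$ meets no other component and lies in one piece of the partition;
- $W$ is contained in, or disjoint from, the closure of each earlier stratum;
- each earlier stratum whose closure contains $W$ is Whitney regular over $W$.

The last condition holds generically by [Whi65]. It can be arranged over $k$, because Teissier's characterization by polar multiplicities [Tei82, V.1.2] shows that the locus of failure is stable under $\operatorname{Aut}(\mathbb C/k)$.

All three conditions survive shrinking $W$. By Lemma 2.1.2, we may therefore take $W$ to be a standard open subset of its closure. Declare these sets to be strata, and let $Y_{d-1}$ be their complement in $Y_d$. ∎

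We say that a morphism of stratified varieties is *dominant on strata* if it maps each stratum dominantly to a stratum. This is no restriction on the underlying morphism.

**Proposition 3.1.3.** *Let $\varphi\colon X\to Y$ be a morphism of varieties, with $Y$ quasi-projective. Then $\varphi$ is dominant on strata for some stratification of $X$ and some anabelian stratification of $Y$.*

*Proof.* Stratify the reduced fibre over a generic point of $Y$, spread out, and apply noetherian induction on $Y$. This yields stratifications $P_0$ and $Q_0$ such that each stratum of $P_0$ maps smoothly to a stratum of $Q_0$. Let $Q$ be an anabelian refinement of $Q_0$. Let $P$ consist of the components of the sets $S\cap\varphi^{-1}(V)$, for $S\in P_0$ and $V\in Q$. Each of these is smooth over $V$, and hence dominates it. ∎

### 3.2 From local to global morphisms

Throughout this subsection, $(Y,Q)$ is a quasi-projective variety with an anabelian stratification, and $(X,P)$ is any stratified variety. We first explain how a functor restricts to strata.

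**Construction 3.2.1.** Let $E\colon\mathbf{Cons}(Y,Q)\to\mathbf{Cons}(X,P)$ be a $k$-functor and let $S\in P$. Consider the open unions of strata $O\subset Y$ with $S\subset E(O)$. They form a prime filter in the lattice of upward closed subsets of $Q$. So there is a unique stratum $V=V(S)$ such that
$$S\subset E(O)\iff V\subset O.$$
Let $O_V$ be the smallest open union of strata containing $V$, and put $O'=O_V\setminus V$. For $F\in\mathbf{Cons}(Y,Q)$, the two maps
$$F\longleftarrow F\times O_V\longrightarrow(F\times O_V)\sqcup_{F\times O'}O'$$
become isomorphisms after applying $E(-)|_S$. The sheaf on the right is $F|_V$ on $V$, a point on $O'$ and empty elsewhere, so it depends only on $F|_V$. Every object of $\mathbf{Loc}(V)$ extends in this way. We obtain a $k$-functor
$$E_S\colon\mathbf{Loc}(V)\to\mathbf{Loc}(S),\qquad E_S(F|_V)\cong(EF)|_S.$$

**Definition 3.2.2.** The $k$-functor $E$ is *dominant* if $E_S$ is dominant for every $S\in P$.

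**Theorem 3.2.3.** *Let $X$ be seminormal. If $\varphi\colon(X,P)\to(Y,Q)$ is dominant on strata, then $\varphi^*$ is a dominant $k$-functor. Conversely, for every dominant $k$-functor*
$$E\colon\mathbf{Cons}(Y,Q)\to\mathbf{Cons}(X,P)$$
*there is a unique $k$-morphism $\varphi\colon X\to Y$, dominant on strata, such that $E\cong\varphi^*$ as $k$-functors. The isomorphism is unique as well.*

*Proof.* The first statement follows from Proposition 2.2.4. For the converse, the same proposition provides dominant morphisms $\varphi_S\colon S\to V(S)$ and isomorphisms
$$\iota_S\colon(EF)|_S\cong\varphi_S^*(F|_{V(S)}),$$
natural in $F$ and compatible with pullback from $k$. We use Lemmas 3.2.4–3.2.6, which are proved below.

*The morphisms $\varphi_S$ glue.* Let $\overline Y$ be the projective closure of $Y$. Let $\Gamma\subset X\times\overline Y$ be the union of the graphs $\Gamma_S$ of the $\varphi_S$. A closed point of $\overline{\Gamma_S}$ is the special point of a trait with generic point in $\Gamma_S$. Apply Lemma 3.2.4 to the projection of this trait to $X$. Since $\overline Y$ is separated, the given closed point lies in $\Gamma$. Thus the constructible set $\Gamma$ is closed.

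Give $\Gamma$ its reduced structure. Then $\Gamma\to X$ is proper and bijective, and hence finite. Its residue field extensions are trivial, since $\Gamma_S\cong S$. As $X$ is seminormal, it is an isomorphism. So $\Gamma$ is the graph of a morphism $\varphi\colon X\to Y$ that restricts to the $\varphi_S$.

*The isomorphisms $\iota_S$ glue.* Let $\gamma$ be a trait in $X$, with special point $x\in T$ and generic point $\eta\in S$. Consider the maps
$$\sigma_F\colon F_{\varphi(\bar x)}\xrightarrow{\ \iota_T^{-1}\ }(EF)_{\bar x}\xrightarrow{\ \tau_\gamma\ }(EF)_{\bar\eta}\xrightarrow{\ \iota_S\ }F_{\varphi(\bar\eta)}.$$
They are $D$-equivariant and natural in $F$. They agree with $\tau_{\varphi\gamma}$ on sheaves pulled back from $k$. By Lemma 3.2.5, they agree with $\tau_{\varphi\gamma}$ for all $F$. By Lemma 3.2.6, the $\iota_S$ therefore define a morphism $EF\to\varphi^*F$. It is an isomorphism, natural in $F$ and compatible with pullback from $k$, since all of this can be checked on strata.

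*Uniqueness.* Suppose that $\varphi^*\cong\psi^*$. Then $\varphi$ and $\psi$ map a given stratum $S$ to the same stratum $V\subset Y_\alpha$. Each generator $g$ from (A3) is either zero or a unit on $V$. In the second case, $\varphi^*g$ and $\psi^*g$ have the same Kummer classes on $S$, so they are equal. Hence $\varphi=\psi$ on every stratum, and therefore on the reduced scheme $X$.

Finally, an automorphism of the $k$-functor $\varphi^*$ is the identity on the stalk at every closed point $x$. This is Lemma 3.2.5 for the constant trait at $\varphi(x)$. Hence the automorphism is the identity. ∎

It remains to prove the three lemmas.

**Lemma 3.2.4.** *In the situation of the proof above, let $\gamma$ be a trait in $X$ with special point $x\in T$ and generic point $\eta\in S$. Then $\varphi_S(\eta)\in Y(K)$ extends to a trait in $Y$ with special point $\varphi_T(x)$.*

*Proof.* Choose $Y_\alpha\supset V(T)$ as in (A3). Let $h$ be one of the functions $g$ or $g-1$, and assume that $b:=h(\varphi_T(x))\in\kappa$ is non-zero. The open set $Y_h\subset Y_\alpha$ on which $h$ does not vanish is a union of strata containing $V(T)$. So the open set $E(Y_h)$ contains $x$, and hence $\eta$. It follows that $V(S)\subset Y_h$, and we put $a:=h(\varphi_S(\eta))\in K^\times$.

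The $\mu_m$-torsor of $m$-th roots of $h$ over $Y_h$, extended by the empty set, is an object $R_m$ of $\mathbf{Cons}(Y,Q)$. Since $E$ is a $k$-functor, $ER_m$ is a $\mu_m$-torsor over $E(Y_h)$. Pull it back along $\gamma$. Using $\iota_T$ and $\iota_S$, we see that its special fibre is the Kummer torsor of $b$, and that its generic fibre is the Kummer torsor of $a$.

By Hensel's lemma, a $\mu_m$-torsor over $\kappa[[t]]$ is determined by its special fibre. Hence $a/b\in(K^\times)^m$ for every $m$. This forces $a$ to have valuation zero. Its residue $a(0)$ then satisfies
$$a(0)/b\in\bigcap_m(\kappa^\times)^m=1.$$

For each generator $g$, at least one of $g$ and $g-1$ is non-zero at $\varphi_T(x)$. Thus $g(\varphi_S(\eta))$ lies in $\kappa[[t]]$ and has residue $g(\varphi_T(x))$. As these functions generate $\mathcal O(Y_\alpha)$, the claim follows. ∎

**Lemma 3.2.5.** *Let $\gamma$ be a trait in $Y$ with special point $y$ and generic point $\eta$. Let $\sigma_F\colon F_{\bar y}\to F_{\bar\eta}$ be $D$-equivariant maps, natural in $F\in\mathbf{Cons}(Y,Q)$, that agree with $\tau_\gamma$ on sheaves pulled back from $k$. Then $\sigma=\tau_\gamma$.*

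*Proof.* Let $j\colon V\hookrightarrow Y$ be the stratum of $\eta$, and let $Z$ be its projective closure. Let $f\colon Z\to\mathbb P^n$ and $U$ be as in (A2). For a finite étale cover $V'\to V$, let $Z'$ be the normalization of $Z$ in $V'$. For a finite set $A$, let $F(V',A)$ be the direct image on $Y$ of the constant sheaf $A$ on $Z'\times_Z(Z\cap Y)$. Equivalently,
$$F(V',A)=j_*\mathcal Hom(V',A).$$
This sheaf is constructible. By (A1) and the local triviality of Whitney stratifications [Mat70], its analytification is locally constant on strata. Hence it belongs to $\mathbf{Cons}(Y,Q)$. Its stalks at $\bar y$ and $\bar\eta$ are $\operatorname{Map}(Z'_{\bar y},A)$ and $\operatorname{Map}(V'_{\bar\eta},A)$.

For any $F$, the restriction $F|_V$ embeds into some $\mathcal Hom(V',A)$. The adjoint map $F\to F(V',A)$ is injective on the stalk at $\bar\eta$. Thus $\sigma$ is determined by its values on the sheaves $F(V',A)$. By naturality in $A$ and the Yoneda lemma, these values are given by precomposition with $D$-equivariant maps
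$$\lambda_{V'}\colon V'_{\bar\eta}\to Z'_{\bar y},$$
which are natural in $V'$.

The universal cover of $V$ is $\widetilde U$, and the normalization of $Z$ in it is the scheme $\widetilde M$ associated with $M=\mathbb P^n$. Choose a lift $\tilde\eta\in\widetilde U(\bar K)$ of $\bar\eta$, and let $V'$ run through the finite Galois quotients of $\widetilde U\to V$. The images of $\tilde\eta$ under the maps $\lambda_{V'}$ define a morphism $\tilde y_\sigma\colon\operatorname{Spec}\bar k\to\widetilde M$ over $\bar y$. By naturality, it determines all the $\lambda_{V'}$.

Apply the hypothesis on sheaves pulled back from $k$ to the covers $V'=V\times_kk'$, with $k'/k$ finite. It shows that $\tilde y_\sigma$ is a $\bar k$-morphism. So $\tilde y_\sigma$ is determined by its underlying closed point, which lies over $f(\bar y)\in\mathbb P^n_{\bar k}$.

An element $d\in D$ moves $\tilde\eta$ in the same way as the deck transformation $s(d)$. Since $\lambda$ commutes with both $D$ and the deck transformations, $s(D)$ fixes this closed point.

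All of this applies equally to $\tau_\gamma$. Proposition 2.3.4, for the trait $f\gamma$, shows that the two closed points coincide. Hence $\sigma=\tau_\gamma$. ∎

**Lemma 3.2.6.** *Let $G,G'\in\mathbf{Cons}(X,P)$. A family of maps $G|_S\to G'|_S$, for $S\in P$, that commutes with $\tau_\gamma$ for all traits $\gamma$ comes from a unique morphism $G\to G'$.*

*Proof.* Uniqueness is clear. For existence, we add one stratum at a time. We may thus assume that $X$ is the union of a closed stratum $T$ and its complement $j\colon X'\hookrightarrow X$, and that the morphism has been constructed over $X'$. By recollement, we need to show that the two resulting maps
$$G|_T\to(j_*j^*G')|_T$$
agree. This can be checked on stalks at closed points $x\in T$.

An element of $G_{\bar x}$ yields two sections of $G'$ over $N\times_XX'$, for some étale neighbourhood $(N,\nu)$ of $\bar x$. The locus on which they differ is closed in $N\times_XX'$. Suppose that $\nu$ lies in its closure. Then there is a trait in $N$ with special point $\nu$ and generic point in this locus. Its image in $X$ violates the hypothesis. So the two sections agree after shrinking $N$. ∎

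### 3.3 Full faithfulness

**Corollary 3.3.1.** *Consider the category of seminormal quasi-projective varieties with anabelian stratifications, and morphisms that are dominant on strata. The construction $\Pi$ embeds it fully faithfully into profinite layered categories over $G_k$, with dominant functors as morphisms. Dominance is here a property of the functor over $G_k$ alone.*

*Proof.* The first statement is Theorem 3.2.3. For the second, note that the strata $S$ of the source are $K(\pi,1)$-spaces. The cohomology of a component of $S_{\bar k}$ in Definition 2.2.1 is therefore that of $\Delta_S$.

The integer $n=\dim V$ is the $\ell$-cohomological dimension of $\Delta_V$. Indeed, that dimension is at most $n$ by Recollection 2.1.3. It is at least $n$ by Proposition 2.2.4, applied to the identity of $V$. ∎

**Corollary 3.3.2.** *Let $(X,P)$ and $(Y,Q)$ be seminormal quasi-projective varieties with anabelian stratifications. Every equivalence $\Pi(X,P)\simeq\Pi(Y,Q)$ over $G_k$ is induced by a unique isomorphism of stratified $k$-varieties. In particular, the group of isomorphism classes of self-equivalences of $\Pi(Y,Q)$ over $G_k$ is $\operatorname{Aut}_k(Y,Q)$.*

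*Proof.* An equivalence induces a bijection on strata and isomorphisms on their fundamental groups. Identity functors are dominant. So, by the second part of Corollary 3.3.1, the equivalence and its inverse are dominant. Theorem 3.2.3 provides morphisms in both directions, and its uniqueness statement shows that they are mutually inverse. ∎

**Remark 3.3.3.** None of the following three hypotheses can simply be omitted.

1. *Seminormality.* The normalization of a cuspidal curve induces an equivalence of étale topoi, but it has no inverse.
2. *Fineness of $Q$.* Stratify $\mathbb A^1$ by the origin and its complement. Every element of $\widehat{\mathbb Z}^\times$ acts on $\pi_1(\mathbb G_m)=\widehat{\mathbb Z}(1)\rtimes G_k$ and induces a self-equivalence of the fundamental category over $G_k$. Only the identity among these is algebraic.
3. *Dominance.* A tangential base point of $V=\mathbb P^1\setminus\{0,1,\infty\}$ defines a $k$-functor $\mathbf{Loc}(V)\to\mathbf{Loc}(\operatorname{Spec}k)$ that comes from no point of $V$. A description of all non-dominant functors would include an answer to Grothendieck's section conjecture for $V$.

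We do not describe the essential image of $\Pi$. We also do not know whether Theorem 3.2.3 extends to targets that are not quasi-projective.

## References

- [AFR19] D. Ayala, J. Francis, N. Rozenblyum, *A stratified homotopy hypothesis*, J. Eur. Math. Soc. 21 (2019).
- [And74] M. P. Anderson, *Exactness properties of profinite completion functors*, Topology 13 (1974).
- [BGH18] C. Barwick, S. Glasman, P. Haine, *Exodromy*, arXiv:1807.03281.
- [Car26] M. Carlson, *Elementary anabelian varieties are anabelian*, arXiv:2604.24898.
- [CHW24] M. Carlson, P. Haine, S. Wolf, *Reconstruction of schemes from their étale topoi*, arXiv:2407.19920.
- [CS24] M. Carlson, J. Stix, *The étale topos reconstructs varieties over sub-$p$-adic fields*, arXiv:2410.22474.
- [Del71] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [Del74] P. Deligne, *La conjecture de Weil I*, Publ. Math. IHÉS 43 (1974).
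- [DW21] S. Douteau, L. Waas, *From homotopy links to stratified homotopy theories*, arXiv:2112.02394.
- [Gro83] A. Grothendieck, *Brief an G. Faltings* (1983), in: Geometric Galois Actions 1, LMS Lecture Note Series 242, 1997.
- [Hai18] P. Haine, *On the homotopy theory of stratified spaces*, arXiv:1811.01119.
- [Hos14] Y. Hoshi, *The Grothendieck conjecture for hyperbolic polycurves of lower dimension*, J. Math. Sci. Univ. Tokyo 21 (2014).
- [Jan20] M. Ørsnes Jansen, *The stratified homotopy type of the reductive Borel–Serre compactification*, arXiv:2012.10777.
- [Mat70] J. Mather, *Notes on topological stability* (1970), Bull. Amer. Math. Soc. 49 (2012).
- [Moc99] S. Mochizuki, *The local pro-$p$ anabelian geometry of curves*, Invent. Math. 138 (1999).
- [Nor02] M. Nori, *Constructible sheaves*, in: Algebra, Arithmetic and Geometry (Mumbai, 2000), Tata Institute, 2002.
- [RZ10] L. Ribes, P. Zalesskii, *Profinite Groups*, 2nd ed., Springer, 2010.
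- [SGA4] M. Artin, A. Grothendieck, J.-L. Verdier, *Théorie des topos et cohomologie étale des schémas*, Lecture Notes in Math. 269, 270, 305.
- [SS16] A. Schmidt, J. Stix, *Anabelian geometry with étale homotopy types*, Ann. of Math. 184 (2016).
- [Stacks] The Stacks Project.
- [Sti13] J. Stix, *Rational Points and Arithmetic of Fundamental Groups*, Lecture Notes in Math. 2054, 2013.
- [Tei82] B. Teissier, *Variétés polaires II*, in: Algebraic Geometry (La Rábida, 1981), Lecture Notes in Math. 961, 1982.
- [Voe90] V. Voevodsky, *Étale topologies of schemes over fields of finite type over $\mathbb Q$*, Izv. Akad. Nauk SSSR Ser. Mat. 54 (1990).
- [Waa24a] L. Waas, *Combinatorial models for stratified homotopy theory*, arXiv preprint, 2024.
- [Waa24b] L. Waas, *Presenting the topological stratified homotopy hypothesis*, arXiv:2403.07686.
- [Whi65] H. Whitney, *Tangents to an analytic variety*, Ann. of Math. 81 (1965).
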